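# On the entropy production and the uniform relaxation properties of Kac's hard sphere particle system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kac's particle system is the mean-field model of the spatially homogeneous Boltzmann equation. It was introduced in order to obtain rates of relaxation to equilibrium that do not depend on the number $N$ of particles. For hard spheres in $\mathbb R^3$ the spectral gap is known to be uniform in $N$, but to our knowledge no uniform rate has been proved for the entropy.

The first contribution of this article is a pair of entropy production inequalities, uniform in $N$, for collisions that conserve momentum and energy. We prove Cercignani's linear inequality for the rate $|v-v_*|^2$, and the "almost Cercignani" inequality for all rates $|v-v_*|^\gamma$ with $0<\gamma\le 2$.

The second contribution is a uniform $H$-theorem. For hard spheres, every initial density satisfies $\mathrm{Ent}(F_t)\le c_j\,(N+\mathrm{Ent}(F_0))\,(1+t)^{-j}$ for all $j$, with constants that depend only on $j$. No chaoticity, symmetry, smoothness or moment condition is needed.

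The proofs combine Foster–Lyapunov functions of the sample moments of sub-ensembles with heat flow interpolation and regression inequalities.

## 1 Introduction

### 1.1 Kac's particle system

In 1956 Kac [15] introduced a jump process on the velocities of $N$ colliding particles. He proposed to explain the trend to equilibrium of a dilute gas through estimates on this process that are uniform in $N$. The basic physical case is that of hard spheres in $\mathbb R^3$, where two particles collide at a rate proportional to their relative speed.

The spectral side of this program is well understood. For Kac's one dimensional model, a uniform gap was proved by Janvresse [14] and computed by Carlen, Carvalho and Loss [5]. The latter authors treated hard spheres in $\mathbb R^3$ in [6]. However, the $\mathbb L_2$-norm of a chaotic initial density is typically exponential in $N$, so a gap gives information only after a time of order $N$. Relative entropy is extensive and does not have this defect.

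For the Boltzmann equation, Cercignani conjectured that the entropy production dominates a multiple of the entropy. This fails for hard spheres [3]. Building on [20], Villani [21] proved it for the rate $1+|v-v_*|^2$, with a constant depending on the directional temperatures. He also showed that it holds with exponent $1+\epsilon$ for physical rates, under smoothness, moment and positivity conditions.

Less is known for the particle system. For the one dimensional model, which does not conserve momentum, Villani [21] proved a uniform linear inequality for the rate $1+v_i^2+v_j^2$. For constant rates the best constant tends to zero with $N$, also in higher dimensions [9]. Carlen, Carvalho and Einav [4] gave a partial solution of the *almost Cercignani conjecture on the sphere*, again in dimension one. One of their inequalities loses a power of $N$. The other is uniform, but its hypothesis is not known to be preserved by the dynamics.

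Mischler and Mouhot [17] obtained uniform relaxation for chaotic data by using the stability of the limit equation. Their entropic rate concerns Maxwell molecules with finite Fisher information. For hard spheres their rates are in Wasserstein distance, as are the propagation of chaos estimates of [12, 18]. Rousset [19] gave a direct Wasserstein estimate for Maxwell molecules. The recent methods based on the monotonicity of the Fisher information [10, 13] require regular initial data.

In this article we prove the almost Cercignani inequality for the three dimensional model, uniformly in $N$, under conditions that the dynamics preserves. We deduce that the entropy per particle decays faster than any power of time, uniformly in $N$ and over all initial laws with bounded entropy per particle. The Boltzmann equation is not used.

Our use of sample moments echoes an idea from the analysis of Ensemble Kalman–Bucy filters by Del Moral and Tugaut [8]. In their setting, the sample mean and covariance of $n$ interacting diffusions solve closed equations, with a martingale part of size $n^{-1/2}$ whose bracket depends only on these statistics. Foster–Lyapunov functions of the sample moments then give estimates that are uniform in the size of the ensemble. Similar equations hold for the Brownian motion on the state space of Kac's process, and for all sub-ensembles at once. The resulting Lyapunov functions serve as weights in an entropy inequality. They assign to each fast particle a sub-ensemble large enough to absorb its energy.

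Three ingredients are borrowed. Heat flow interpolation of conditional entropies comes from [20, 21]; see also [7]. The chain inequality in Lemma 1.1 is a commutative case of the entropy difference lemma of Gao, Junge, LaRacuente and Li [11]. The moment estimate in Lemma 9.1 is a known consequence of Povzner's inequality [2, 17, 18].

### 1.2 Organization of the article

Section 2 defines the collision process and its sub-ensembles. Section 3 states the results, and Section 4 discusses their hypotheses. Section 5 bounds the entropy by weighted conditional entropies of sub-ensembles. Section 6 reduces these to binary collisions. Sections 7 to 9 prove the three theorems, and Section 10 lists open questions. A three-particle inequality is proved in the appendix.

### 1.3 Some basic notation and preliminary results

We set $[N]=\{1,\dots,N\}$ and $\log_+=\max(\log,0)$. The letters $e$ and $T$ denote subsets of $[N]$ with two and three elements. We write $\mathrm{Av}_e$, $\mathrm{Av}_T$ and $\mathrm{Av}_{|B|=n}$ for uniform averages over subsets.

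The relation $X\lesssim Y$ means $X\le cY$, where $c$ depends at most on the parameters $\gamma$ and $k$ introduced below. In particular $c$ never depends on the number of particles.

On a probability space $(\Omega,\sigma)$ we write $\sigma(F)=\int F\,d\sigma$. For $F\ge0$ and $a,b\geq 0$ we set
$$\mathrm{Ent}(F)=\sigma(F\log F)-\sigma(F)\log\sigma(F),\qquad \Phi(a,b)=a\log(a/b)-a+b\ \ge0,$$
with $\Phi(0,0)=0$. If $E$ is a conditional expectation and $w=Ew\ge0$ is bounded, then
$$\sigma\big(w\,\Phi(F,EF)\big)=\sigma\big(w\,[F\log F-EF\log EF]\big).\tag{1}$$

**Lemma 1.1.** *Let $E_1,\dots,E_j$ be conditional expectations. Assume that $K=E_1\cdots E_j$ has a kernel with respect to $\sigma$ such that $|K(x,y)-1|\le1/4$. Then every bounded probability density $F$ satisfies*
$$\mathrm{Ent}(F)\le2\sum_{i\le j}\sigma\big(\Phi(F,E_iF)\big).$$

*Proof.* Write $H(F|G)=\sigma(\Phi(F,G))$ for probability densities $F,G$. The chain rule and the data processing inequality give
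$$H(F|EG)=H(F|EF)+H(EF|EG)\le H(F|EF)+H(F|G).$$
By induction, $H(F|KF)\le\sum_iH(F|E_iF)$. Since $K$ is doubly stochastic, Pinsker's inequality gives
$$\sigma(F\log KF)\le\sigma\big(F(KF-1)\big)\le\tfrac14\|F-1\|_1^2\le\tfrac12\mathrm{Ent}(F).$$
Finally, $\mathrm{Ent}(F)=H(F|KF)+\sigma(F\log KF)$. ∎

## 2 Description of the models

### 2.1 The Boltzmann sphere and its sub-ensembles

For $N\ge3$, let $\sigma$ be the uniform probability measure on
$$\mathbb S_N=\Big\{v\in(\mathbb R^3)^N:\ \sum_iv_i=0,\quad\sum_i|v_i|^2=N-1\Big\}.$$
This is a sphere in a Euclidean space of dimension $3(N-1)$. Any other energy proportional to $N$ only changes time by a bounded factor.

For a nonempty $B\subset[N]$ with $n$ elements we define
$$m_B=\frac1n\sum_{i\in B}v_i,\qquad\theta_B=\frac1{n-1}\sum_{i\in B}|v_i-m_B|^2\quad(n\geq 2),\qquad x_B=\frac1n\sum_{i\in B}(1+|v_i|^2).$$
Thus $\theta_B$ is the trace of the sample covariance matrix of $B$. We have
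$$\theta_{\{a,b\}}=\tfrac12|v_a-v_b|^2,\qquad \theta_B=\mathrm{Av}_{e\subset B}\,\theta_e\le 2x_B,\qquad \theta_{[N]}=1.$$
We also use the empirical moments
$$M_j=\frac1N\sum_i(1+|v_i|^2)^j.$$
The equilibrium moments $\sigma(M_j)$ are bounded uniformly in $N$.

For $n\ge2$, let $P_B$ be the orthogonal projection given by $(P_Bv)_i=(v_i-m_B)1_{i\in B}$. Let $E_B$ be the conditional expectation under $\sigma$ given $(v_i)_{i\notin B}$. Equivalently, $E_B$ averages over the orthogonal group of the range of $P_B$, which acts on $\mathbb S_N$ by isometries.

The orbits of this action are called *$B$-fibres*, and a function that is constant on them is called *$B$-invariant*. When $\theta_B>0$, the map $v\mapsto((v_i-m_B)/\sqrt{\theta_B})_{i\in B}$ identifies a $B$-fibre with $\mathbb S_n$.

We set $\Phi_B(F)=\Phi(F,E_BF)$. By (1) and Jensen's inequality,
$$\sigma\big(w\,\Phi_{B'}(F)\big)\le\sigma\big(w\,\Phi_B(F)\big)\quad\text{if $B'\subset B$ and $w\ge0$ is $B$-invariant.}\tag{2}$$

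### 2.2 The collision process

Fix $\gamma\in(0,2]$ and set $s=\gamma/2$. For $e=\{a,b\}$ we write $z_e=v_a-v_b$. The operator $E_e$ keeps $v_a+v_b$ and $|z_e|$ and gives $z_e$ a uniform direction, so it describes an isotropic elastic collision. Kac's master equation is
$$\partial_tF_t=\mathcal LF_t,\qquad\mathcal LF=N\,\mathrm{Av}_e\,|z_e|^\gamma\,(E_eF-F).$$
**Hard spheres correspond to $\gamma=1$.** The Markov generator $\mathcal L$ is bounded and self-adjoint on $\mathbb L_2(\sigma)$. Its entropy production satisfies
$$-\sigma(\mathcal LF\,\log F)=N\,\mathrm{Av}_e\,\sigma\big(|z_e|^\gamma[\Phi(F,E_eF)+\Phi(E_eF,F)]\big)\ \ge\ \mathcal D_\gamma(F),\tag{3}$$
where
$$\mathcal D_\gamma(F):=N\,\mathrm{Av}_e\,\sigma\big(|z_e|^\gamma\,\Phi_e(F)\big).$$

## 3 Statement of the main results

### 3.1 Entropy production inequalities

The first result is Cercignani's inequality for the momentum conserving particle system with quadratic rate.

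**Theorem 3.1.** *There is a universal constant $c$ such that, for all $N\ge3$ and all probability densities $F$ with finite entropy,*
$$\mathrm{Ent}(F)\le c\,\mathcal D_2(F).$$
*In particular, when $\gamma=2$ we have $\mathrm{Ent}(F_t)\le \exp(-t/c)\,\mathrm{Ent}(F_0)$.*

The second result is the almost Cercignani inequality. For a bounded probability density we set $\Lambda(F)=N+\log\|F\|_\infty$.

**Theorem 3.2.** *Let $\gamma\in(0,2]$ and let $k\ge4$ be an integer. For all $N\ge3$ and all bounded probability densities $F$,*
$$\mathrm{Ent}(F)\le c(\gamma,k)\ \mathcal D_\gamma(F)^{1-3/k}\ \big[\Lambda(F)\,\sigma(FM_{4k^2})\big]^{3/k}.$$

Suppose for instance that $F\le \exp(aN)$ and $\sigma(FM_{4k^2})\le a$. Then, with $\epsilon=3/(k-3)$,
$$\frac{\mathcal D_\gamma(F)}N\ \ge\ c(\gamma,k,a)\left(\frac{\mathrm{Ent}(F)}N\right)^{1+\epsilon}\quad\text{for some } c(\gamma,k,a)>0.\tag{4}$$

### 3.2 A uniform relaxation theorem

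**Theorem 3.3.** *Let $\gamma\in(0,2]$ and $j\ge1$. For all $N\ge3$, all initial probability densities $F_0$ and all $t\ge0$,*
$$\frac{\mathrm{Ent}(F_t)}N\ \le\ \frac{c(\gamma,j)}{(1+t)^{j}}\left(1+\frac{\mathrm{Ent}(F_0)}N\right).$$

Pinsker's inequality turns this into an estimate on the joint law of all the particles.

**Corollary 3.4.** *If $\mathrm{Ent}(F_0)\le N^a$, then for all $\epsilon>0$ and $j\ge1$,*
$$t\ge N^\epsilon\quad\Longrightarrow\quad\|F_t-1\|_{\mathbb L_1(\sigma)}\le c(\gamma,a,\epsilon,j)\,N^{-j}.$$

## 4 Some comments on the hypotheses

Both conditions used in (4) persist under the dynamics. The norm $\|F_t\|_\infty$ does not increase, and the moments are controlled by Lemma 9.1. The bound $F\le \exp(aN)$ holds for the normalized restriction of $f^{\otimes N}$ to $\mathbb S_N$ whenever $f$ is bounded and lies above a multiple of a Gaussian density.

The condition $\gamma>0$ in Theorem 3.3 is necessary. Take $\gamma=0$ and start from $\sigma$ conditioned on $|v_1|^2\ge N/2$, which has entropy of order $N$. At any fixed time, with probability at least $1/2$, an energy of at least $N/2$ is carried by a number of particles that is bounded in $N$. For large $N$ this event has $\sigma$-probability at most $\exp(-cN)$, with $c>0$ universal. Hence $\liminf_N\mathrm{Ent}(F_t)/N\ge c/2$ for every $t$.

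For $\gamma<2$ we obtain every polynomial rate, but we do not prove an exponential one.

## 5 Sub-ensembles and the heat flow

### 5.1 Sample moment diffusions

Let $\Delta$ and $\nabla$ be the Laplace–Beltrami operator and the gradient of $\mathbb S_N$. The next lemma resembles the perturbation theorem of [8].

**Lemma 5.1.** *Let $|B|=n\geq1$. Along the diffusion with generator $\Delta$,*
$$dx_B=6\Big(2-\frac1N-x_B\Big)dt+\frac{d\mathcal M_t}{\sqrt n},\qquad\partial_t\langle\mathcal M\rangle_t=8\Big(x_B-1-\frac nN|m_B|^2-\frac{n(x_B-1)^2}{N-1}\Big),$$
*where $\mathcal M$ is a martingale. Moreover, let $\kappa\ge1$ and $\rho>0$, and let $g(x)=x^\kappa$ or $g(x)=x^\kappa/(\rho^\kappa+x^\kappa)$. Then*
$$\Delta\,g(x_B)\le(6\kappa+4\kappa^2)\,g(x_B).\tag{5}$$

*Proof.* On a sphere of radius $r$ in dimension $d$, a quadratic form $Q$ satisfies $\Delta Q=2\,\mathrm{tr}\,Q-2dQ/r^2$. Here $d/r^2=3$. The form $Q=\sum_{i\in B}|v_i|^2=n(x_B-1)$ has trace $3n(1-1/N)$ on the space $\{\sum v_i=0\}$. This gives the drift.

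Projecting the Euclidean gradient of $Q$ on the tangent space gives
$$|\nabla Q|^2=4\big(Q-n^2|m_B|^2/N-Q^2/(N-1)\big),$$
and hence the bracket.

In particular $\Delta x_B\le6$ and $|\nabla x_B|^2\le4x_B$. Both choices of $g$ satisfy $0\le xg'\le\kappa g$ and $x^2g''\le\kappa^2g$. Since $x_B\ge1$, (5) follows. ∎

The constant in (5) does not depend on $N$, on $n$ or on the threshold $\rho$.

### 5.2 A weighted factorization of the entropy

For $v,p\in(\mathbb R^3)^N$, consider the residual of the regression of $p$ on $v$ within $B$:
$$q_B(p)=\min_{\alpha\in\mathbb R^3,\ \beta\in\mathbb R}\ \sum_{i\in B}|p_i-\alpha-\beta v_i|^2.$$
It is determined by sample covariances, through
$$(n-1)\,\theta_B\,q_B(p)=|P_Bv|^2\,|P_Bp|^2-\langle P_Bv,P_Bp\rangle^2.\tag{6}$$
When $\theta_B>0$, $q_B(p)$ is the squared norm of the projection of $p$ on the tangent space of the $B$-fibre through $v$. If $p$ is tangent to $\mathbb S_N$, then $q_{[N]}(p)=|p|^2$.

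**Proposition 5.2.** *For $|B|\ge 2$, let $\psi_B\ge0$ be smooth functions with $\Delta\psi_B\le\lambda\psi_B$ for some $\lambda\geq0$. Assume that $\psi_B$ is $B$-invariant for $B\ne[N]$, and that*
$$|p|^2\le\sum_B\psi_B(v)\,q_B(p)$$
*for every $v\in\mathbb S_N$ and every tangent vector $p$ at $v$. Then every bounded $F\ge0$ satisfies*
$$\mathrm{Ent}(F)\le2\exp(\lambda)\sum_B\sigma\big(\psi_B\,\Phi_B(F)\big).$$

*Proof.* By (1) and bounded convergence, we may assume that $F$ is smooth and positive. Set $f_t=\exp(t\Delta)F$. Since $E_B$ is an average of isometries, $E_Bf_t$ also solves the heat equation. Computing the Hessian of $\Phi$, we find
$$(\partial_t-\Delta)\,\Phi_B(f_t)=-f_t\,\big|\nabla\log(f_t/E_Bf_t)\big|^2\le-f_t\,q_B(\nabla\log f_t)\quad\text{a.e.}$$
The inequality holds because $E_Bf_t$ is constant on $B$-fibres. We multiply by $\exp(-\lambda t)\psi_B$, integrate by parts and use $\Phi_B\ge0$. This gives
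$$\int_0^1\sigma\big(\psi_B\,f_t\,q_B(\nabla\log f_t)\big)\,dt\le \exp(\lambda)\,\sigma\big(\psi_B\,\Phi_B(F)\big).$$
By assumption, the sum over $B$ of the left-hand sides is at least
$$\int_0^1\sigma\big(f_t|\nabla\log f_t|^2\big)dt=\mathrm{Ent}(F)-\mathrm{Ent}(f_1).$$
The Ricci curvature of $\mathbb S_N$ is $(3N-5)/(N-1)\ge2$. The Bakry–Émery criterion [1, Section 5.7] therefore gives $\mathrm{Ent}(f_1)\le \exp(-4)\,\mathrm{Ent}(F)$. ∎

### 5.3 Regression inequalities

**Lemma 5.3.** *For all $v,p$ and every $S\subset[N]$ with $n\ge3$ elements,*
$$\theta_S\,q_S(p)\le(n-2)\,\mathrm{Av}_{T\subset S}\,\theta_T\,q_T(p).$$

*Proof.* The case $n=3$ is trivial, so let $n\ge4$. Denote by $G_B$ the right-hand side of (6). It is unchanged when we translate $v$ or replace $p_i$ by $p_i-\alpha-\beta v_i$. We may thus assume that
$$\sum_Sv_i=\sum_Sp_i=0,\qquad\sum_Sv_i\cdot p_i=0.$$
Set $a_{ij}=|v_i-v_j|^2$, $b_{ij}=(v_i-v_j)\cdot(p_i-p_j)$ and $c_{ij}=|p_i-p_j|^2$. Then
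$$9G_T=\Big(\sum_{e\subset T}a_e\Big)\Big(\sum_{e\subset T}c_e\Big)-\Big(\sum_{e\subset T}b_e\Big)^2.$$
Each pair lies in $n-2$ triples, and two distinct pairs with a common element lie in exactly one. Therefore
$$9\sum_{T\subset S}G_T=(n-4)\sum_{e\subset S}(a_ec_e-b_e^2)+\sum_{i,j,l\in S}(a_{ij}c_{il}-b_{ij}b_{il}).$$
The first sum is nonnegative. With $A=\sum_S|v_i|^2$ and $C=\sum_S|p_i|^2$, the second one equals
$$\sum_{i\in S}\Big[(n|v_i|^2+A)(n|p_i|^2+C)-n^2(v_i\cdot p_i)^2\Big]\ge3nAC=3nG_S.$$
Thus $nG_S\le3\sum_TG_T$, which is the claim by (6). ∎

In Lemma 5.3 a fast particle receives a weight of the order of its energy. The next lemma lowers this weight by placing the particle in a larger sub-ensemble. From now on, $\sum_n$ runs over the powers of two with $4\le n\le N$.

**Lemma 5.4.** *Let $R\ge1$, and let $v\in\mathbb S_N$ satisfy $M_2(v)\le R$. For every tangent vector $p$ at $v$,*
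$$|p|^2\lesssim R^2N\Big[\mathrm{Av}_T\,q_T(p)+\sum_nn^{s-1}\,\mathrm{Av}_{|B|=n}\,1_{\{x_B\ge Rn^s\}}\,q_B(p)\Big].$$

*Proof.* For $n\in\{4,8,16,\dots\}$, say that particle $i$ has *level $n$* if
$$4Rn^{1+s}\le|v_i|^2<4R(2n)^{1+s}.$$
There are at most $N/(4n)$ particles of level $n$. Let $S$ be the set of particles that have no level. They satisfy $|v_i|^2\le64R$.

*Slow particles.* The particles outside $S$ have $|v_i|^2\ge16R$. Their number is at most $N/16$. Since $M_2\le R$, their total energy is also at most $N/16$. As the total momentum is zero, $|\sum_Sv_j|\le N/16$. Hence
$$\sum_{j,l\in S}|v_j-v_l|^2=2|S|\sum_S|v_j|^2-2\Big|\sum_Sv_j\Big|^2\ge N^2.\tag{7}$$
In particular $\theta_S\ge1/2$. Since $|S|\ge\max(3,15N/16)$, Lemma 5.3 gives
$$q_S(p)\lesssim RN\,\mathrm{Av}_T\,q_T(p).\tag{8}$$
Now subtract from every $p_i$ the function $\alpha+\beta v_i$ that is optimal for $S$. This leaves all the $q_B$ unchanged. It does not decrease $|p|$, because the original $p$ is tangent. We may therefore assume that $\sum_S|p_j|^2=q_S$.

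*Fast particles.* Let $i$ have level $n$, and let $B\ni i$ have $n$ elements. Let $(\alpha,\beta)$ be optimal for $B$, and set
$$\omega_B=n^{-2}\sum_{j,l\in B\cap S}|v_j-v_l|^2\lesssim R.$$
For $j,l\in S$ we have
$$(|\alpha|^2+\beta^2)\,|v_j-v_l|^2\lesssim R\,\big(|\alpha+\beta v_j|^2+|\alpha+\beta v_l|^2\big).$$
Indeed, $\beta(v_j-v_l)$ is the difference of the two vectors on the right, and $|\alpha|\le|\alpha+\beta v_j|+8\sqrt R\,|\beta|$. Summing over $j,l\in B\cap S$ gives
$$n\,\omega_B\,(|\alpha|^2+\beta^2)\lesssim R\Big(q_B+\sum_{j\in B\cap S}|p_j|^2\Big).$$
Also $|p_i|^2\lesssim q_B+|v_i|^2(|\alpha|^2+\beta^2)$ and $|v_i|^2\ge n$. Hence
$$\omega_B\,|p_i|^2\lesssim\frac{R|v_i|^2}n\Big(q_B+\sum_{j\in B\cap S}|p_j|^2\Big).\tag{9}$$

Choose $B\ni i$ uniformly, and let $\Omega_i$ be the event that $i$ is its only particle of level $n$. Given that $B$ contains two prescribed elements of $S$, the expected number of other particles of level $n$ in $B$ is at most $\frac{n-3}{N-3}\cdot\frac N{4n}\le\frac14$. By (7),
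$$\mathrm{Av}_{B\ni i}\,1_{\Omega_i}\,\omega_B\ge\frac34\cdot\frac{(n-1)(n-2)}{n^2}\ge\frac14.$$
We multiply (9) by $1_{\Omega_i}$ and average. Since $|v_i|^2\le16Rn^{1+s}$, we obtain
$$|p_i|^2\lesssim R^2n^s\,\mathrm{Av}_{B\ni i}\,1_{\Omega_i}\,q_B+\frac{R|v_i|^2}N\,q_S.$$
A given set $B$ is counted for at most one particle of level $n$, and in that case $x_B\ge Rn^s$. Therefore
$$\sum_{i\text{ of level }n}\mathrm{Av}_{B\ni i}\,1_{\Omega_i}\,q_B\le\frac Nn\,\mathrm{Av}_{|B|=n}\,1_{\{x_B\ge Rn^s\}}\,q_B.$$
We conclude by summing over all particles, using $\sum_i|v_i|^2\le N$ and (8). ∎

## 6 From sub-ensembles to binary collisions

### 6.1 Triples

**Lemma 6.1.** *There is a universal constant $c$ such that, for every triple $T$, every bounded $T$-invariant $w\ge0$ and every bounded $F\ge0$,*
$$\sigma\big(w\,\Phi_T(F)\big)\le c\sum_{e\subset T}\sigma\big(w\,1_{\{\theta_T<4\theta_e\}}\,\Phi_e(F)\big).$$

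The proof is given in the appendix. The indicator allows us to handle collision rates that vanish at $z_e=0$.

**Lemma 6.2.** *Let $R\geq 1$, and let $F\ge0$ be bounded and vanish outside $\{M_2\le R\}$. Then*
$$N\,\mathrm{Av}_T\,\sigma\big(x_T^s\,\Phi_T(F)\big)\lesssim R^{1-s}\,\mathcal D_\gamma(F).$$

*Proof.* If $e\subset T$ and $\theta_T<4\theta_e$, then $x_T\lesssim x_e$. Lemma 6.1 thus gives
$$\mathrm{Av}_T\,\sigma\big(x_T^s\Phi_T(F)\big)\lesssim\mathrm{Av}_e\,\sigma\big(x_e^s\Phi_e(F)\big).$$
Fix $e=\{a,b\}$, and set $X_l=\theta_{e\cup\{l\}}/x_e$ for $l\notin e$. We have
$$6\sum_{l\notin e}\theta_{e\cup\{l\}}\ge\frac12\sum_{l\in[N]}\big(|v_l-v_a|^2+|v_l-v_b|^2\big)\ge(N-1)\,x_e,$$
so $\mathrm{Av}_lX_l\ge1/6$. Moreover $X_l\lesssim1+|v_l|^2$, so $\mathrm{Av}_lX_l^2\lesssim R$ on $\{M_2\le R\}$. Hölder's inequality reads
$$(\mathrm{Av}_lX_l)^{2-s}\le\mathrm{Av}_lX_l^s\ (\mathrm{Av}_lX_l^2)^{1-s}.$$
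On $\{M_2\le R\}$ it yields
$$x_e^s\lesssim R^{1-s}\,\mathrm{Av}_{T\supset e}\,\theta_T^s.$$
Both sides are $e$-invariant, and $\Phi_e(F)$ vanishes on the $e$-fibres that miss $\{M_2\le R\}$. Using (2), and then Lemma 6.1 again, we get
$$\mathrm{Av}_e\,\sigma\big(x_e^s\Phi_e(F)\big)\lesssim R^{1-s}\,\mathrm{Av}_T\,\sigma\big(\theta_T^s\Phi_T(F)\big)\lesssim R^{1-s}\,\mathrm{Av}_e\,\sigma\big(\theta_e^s\Phi_e(F)\big).$$
Since $\theta_e^s\le|z_e|^\gamma$, the lemma follows. ∎

### 6.2 Large sub-ensembles

For a large sub-ensemble we allow an additive error proportional to its size.

**Lemma 6.3.** *Let $|B|=n\ge3$, let $w\ge0$ be bounded and $B$-invariant, and let $F\ge0$ be bounded. Then*
$$\sigma\big(w\,\Phi_B(F)\big)\lesssim n\,\mathrm{Av}_{T\subset B}\Big[\sigma\big(w\,\Phi_T(F)\big)+\sigma\big(wF\,[1+\log_+(\theta_B/\theta_T)]\big)\Big].$$

*Proof.* By working on each $B$-fibre and using homogeneity, it suffices to treat a probability density $F$ on $\mathbb S_n$, with $w=1$ and $\theta_B=1$. Fix a pair $e$, and set $I=[n]\setminus e$ and $T_i=e\cup\{i\}$ for $i\in I$.

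Consider the uniform measure on a sphere of radius $r$ in $\mathbb R^d$. Its projection on $\mathbb R^{d-3}$ has density
$$\frac{\Gamma(d/2)}{\pi^{(d-3)/2}\,\Gamma(3/2)\,r^{d-2}}\ \sqrt{r^2-|y|^2}.$$
We take $d=3(n-1)$ and $r^2=n-1$, and make a linear change of variables with Jacobian $(n/2)^{3/2}$. It follows that $v_I$ has density $c_n|z_e|$ under $\sigma$, where $|\log c_n|\lesssim n$ by Stirling's formula. By scaling, the conditional density of $v_i$ given $v_{I\setminus\{i\}}$ is $c_3\,|z_e|\,\theta_{T_i}^{-2}$.

Let $h$ denote differential entropy under $F\sigma$. All the terms below are finite because $F$ is bounded. We have
$$\mathrm{Ent}(E_eF)=-h(v_I)-\sigma\big(F\log(c_n|z_e|)\big)$$
and
$$\sigma\big(\Phi_{T_i}(F)\big)\ge\mathrm{Ent}(E_eF)-\mathrm{Ent}(E_{T_i}F)=-h(v_i\,|\,v_{I\setminus\{i\}})-\sigma\big(F\log(c_3|z_e|\theta_{T_i}^{-2})\big).$$
Conditioning reduces entropy, so $h(v_I)\ge\sum_{i\in I}h(v_i\,|\,v_{I\setminus\{i\}})$. Hence, for a universal $c$,
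$$\mathrm{Ent}(E_eF)\le\sum_{i\in I}\sigma\big(\Phi_{T_i}(F)\big)+cn+\sigma\Big(F\Big[(n-3)\log|z_e|-2\sum_{i\in I}\log\theta_{T_i}\Big]\Big).$$
Since $|z_e|^2\le6\theta_{T_i}$ for every $i$, the last bracket is at most $n+2\sum_i\log_+(1/\theta_{T_i})$. Finally, (2) gives
$$\mathrm{Ent}(F)-\mathrm{Ent}(E_eF)=\sigma(\Phi_e(F))\le\sigma(\Phi_{T_i}(F)).$$
We conclude by averaging over $e$. ∎

The logarithmic term is controlled by the entropy itself.

**Lemma 6.4.** *Every bounded probability density $F$ on $\mathbb S_N$ satisfies*
$$N\,\mathrm{Av}_e\,\sigma\big(F\log_+(1/\theta_e)\big)\lesssim N+\mathrm{Ent}(F).$$

*Proof.* Take $j=\lfloor N/2\rfloor$ disjoint pairs $e_1,\dots,e_j$. Under $\sigma$, the variables $\theta_{e_i}/(N-1)$ are $j$ coordinates of a Dirichlet vector with $N-1$ parameters equal to $3/2$. With $\alpha=3(N-1)/2$, this gives
$$\sigma\Big(\prod_i\theta_{e_i}^{-1}\Big)=\Big(\frac2{N-1}\Big)^j\frac{\Gamma(\alpha)}{\Gamma(\alpha-j)}\le3^j.$$
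The variational formula for the entropy yields
$$\sum_i\sigma\big(F\log(1/\theta_{e_i})\big)\le\mathrm{Ent}(F)+j\log3.$$
We average over the choice of the pairs, and use $\log_+(1/\theta)\le\log(1/\theta)+\theta$ and $\mathrm{Av}_e\,\theta_e=1$. ∎

## 7 Proof of Theorem 3.1

By Lemma 5.3, every tangent vector satisfies $|p|^2\le2N\,\mathrm{Av}_T\,x_T\,q_T(p)$. By (5), Proposition 5.2 applies to these weights. For bounded $F$ we obtain
$$\mathrm{Ent}(F)\lesssim N\,\mathrm{Av}_T\,\sigma\big(x_T\Phi_T(F)\big)\lesssim\mathcal D_2(F).$$
The second inequality is Lemma 6.2 with $s=1$ and $R=\sup M_2$. For a general $F$, we apply this to $\min(F,m)$ and let $m\to\infty$, using (1).

If $F_0$ is bounded above and away from zero, the exponential decay follows from (3) and Grönwall's lemma. A general $F_0$ with finite entropy is a limit of such densities, in $\mathbb L_1$ and with convergence of the entropies. The semigroup is continuous on $\mathbb L_1$ and the entropy is lower semicontinuous, so the estimate passes to the limit. ∎

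## 8 Proof of Theorem 3.2

Write $\Lambda=\Lambda(F)$ and $\mu=\sigma(FM_{4k^2})\ge1$. We shall prove that
$$\mathrm{Ent}(F)\lesssim R^3\,\mathcal D_\gamma(F)+R^{3-k}\Lambda\mu\qquad\text{for all }R\ge1.\tag{10}$$
This implies the theorem. If $\mathcal D_\gamma(F)\le\Lambda\mu$, we take $R^k=\Lambda\mu/\mathcal D_\gamma(F)$, or let $R\to\infty$ if $\mathcal D_\gamma(F)=0$. Otherwise we use $\mathrm{Ent}(F)\le\Lambda$.

Fix $R\ge1$ and set
$$A=\{M_{2k}\le R\},\qquad G=F1_A,\qquad\delta=\sigma(F1_{A^c}).$$
Markov's and Jensen's inequalities give $\delta\le R^{-2k}\mu$. If $\delta>1/2$, then $\mathrm{Ent}(F)\le2\delta\Lambda$ and (10) holds. We assume from now on that $\delta\le1/2$.

**Step 1: factorization.** For $|B|=n$ we use the Lyapunov weight
$$\psi_B=\frac{x_B^k}{(Rn^s)^k+x_B^k}.$$
It is at least $1/2$ on $\{x_B\ge Rn^s\}$. The function $u=R^{-k}M_{2k}$ is at least $1$ on $\{M_2>R\}$. Lemma 5.4 therefore gives, at every point of $\mathbb S_N$ and for every tangent vector $p$,
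$$|p|^2\lesssim R^2N\Big[\mathrm{Av}_T\,q_T+\sum_nn^{s-1}\mathrm{Av}_{|B|=n}\,\psi_B\,q_B\Big]+u\,q_{[N]}.$$
Since $u$ is a positive combination of the functions $x_{\{i\}}^{2k}$, inequality (5) applies to all these weights, with a constant that depends only on $k$. Proposition 5.2 yields
$$\mathrm{Ent}(G)\lesssim R^2N\big[\mathrm{Av}_T\,\sigma(\Phi_T(G))+J\big]+\sigma\big(u\,\Phi(G,1-\delta)\big),\tag{11}$$
where
$$J=\sum_nn^{s-1}\,\mathrm{Av}_{|B|=n}\,\sigma\big(\psi_B\,\Phi_B(G)\big).$$
We have $\Phi(G,1-\delta)\le\Lambda G+1$. So the last term in (11) is at most $R^{1-k}\Lambda+R^{-k}\sigma(M_{2k})\lesssim R^{1-k}\Lambda$.

**Step 2: reduction to triples.** If $N=3$ then $J=0$, so let $N\ge4$. Define the $T$-invariant function
$$W_T=\sum_nn^s\,\mathrm{Av}_{B\supset T,\ |B|=n}\ \psi_B.$$
Lemma 6.3 and the bound $1+\log_+\theta_B\lesssim x_B$ give $J\lesssim J_1+J_2+J_3$, with
$$J_1=\mathrm{Av}_T\,\sigma\big(W_T\Phi_T(G)\big),\qquad J_2=\mathrm{Av}_T\,\sigma\big(G\,W_T\log_+(1/\theta_T)\big),$$
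$$J_3=\sum_nn^s\,\mathrm{Av}_{|B|=n}\,\sigma\big(G\,\psi_B\,x_B\big).$$
For $B\supset T$ we have $x_B\le3x_T/n+x_{B\setminus T}$. Hence
$$\psi_B\lesssim\min\Big\{1,\Big(\frac{x_T}{Rn^{1+s}}\Big)^k\Big\}+\frac{x_{B\setminus T}^k}{(Rn^s)^k}.$$
On $A$, Jensen's inequality gives $\mathrm{Av}_{B\supset T}\,x_{B\setminus T}^k\le\frac N{N-3}M_k\le4R$. The sums over $n$ are geometric, because $s>0$ and $n$ is dyadic. In particular $\sum_nn^s\min\{1,(x/n)^k\}\lesssim x^s$ for $x\ge1$. We obtain, on $A$, the two estimates
$$W_T\lesssim x_T^s\qquad\text{and}\qquad W_T\lesssim R^{-k}\,(x_T^k+R).\tag{12}$$

Both sides of the first estimate are $T$-invariant, and $\Phi_T(G)$ vanishes on the $T$-fibres that miss $A$. Hence
$$J_1\lesssim\mathrm{Av}_T\,\sigma\big(x_T^s\Phi_T(G)\big).$$

To bound $J_2$, write $T=e\cup\{i\}$. If $\theta_T<1$, then $x_T\lesssim1+|v_i|^2$. Also $\theta_e\le3\theta_T$. We use the second estimate in (12) and average first over $i$. Lemma 6.4 then gives
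$$NJ_2\lesssim R^{1-k}N\,\mathrm{Av}_e\,\sigma\big(F\log_+(3/\theta_e)\big)\lesssim R^{1-k}\Lambda.$$

Finally, $\mathrm{Av}_{|B|=n}\,x_B^{k+1}\le M_{k+1}\le R$ on $A$, so $J_3\lesssim R^{1-k}$.

We insert these bounds in (11), recall that $x_T\geq1$, and apply Lemma 6.2 to $G$. The result is
$$\mathrm{Ent}(G)\lesssim R^3\,\mathcal D_\gamma(G)+R^{3-k}\Lambda.\tag{13}$$

**Step 3: removal of the truncation.** Since $\sigma(G)\le1$,
$$\mathrm{Ent}(F)\le\mathrm{Ent}(G)+\delta\Lambda.\tag{14}$$
For a pair $e$, set $\pi=E_e(F1_{A^c})/E_eF$. Let $h_2(\pi)\le2\sqrt\pi$ be the binary entropy of $\pi$. On each $e$-fibre we have the identity
$$E_e\Phi_e(G)+E_e\Phi_e(F1_{A^c})=E_e\Phi_e(F)+(E_eF)\,h_2(\pi).$$
The Cauchy–Schwarz inequality gives
$$\sigma\big(|z_e|^\gamma\Phi_e(G)\big)\le\sigma\big(|z_e|^\gamma\Phi_e(F)\big)+2\sqrt{\delta\,\sigma(F|z_e|^{2\gamma})}.$$
Since $\mathrm{Av}_e\,\sigma(F|z_e|^{2\gamma})\lesssim\mu$, it follows that
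$$\mathcal D_\gamma(G)\lesssim\mathcal D_\gamma(F)+NR^{-k}\mu.$$
Together with (13) and (14), this proves (10). ∎

## 9 Proof of Theorem 3.3

### 9.1 Uniform moment estimates

**Lemma 9.1.** *For every integer $j\ge2$, all $N\geq3$ and all initial densities,*
$$\sup_{t\ge1}\sigma(F_tM_j)\le c(\gamma,j)\qquad\text{and}\qquad\sup_{t\ge0}\sigma(F_tM_j)\le c(\gamma,j)\,\sigma(F_0M_j).$$

*Proof.* Set $\nu_r=N^{-1}\sum_i|v_i|^{2r}$, so that $\nu_r\le1$ for $0<r\le1$. Consider a collision between particles with energies $x=|v_a|^2$ and $y=|v_b|^2$. The outgoing energies are $(x+y)(1\pm\rho U)/2$, where $\rho\in[0,1]$ and $U$ is uniform on $[-1,1]$. By convexity, the mean change of $x^j+y^j$ is at most
$$\frac2{j+1}(x+y)^j-x^j-y^j\le-\frac13(x^j+y^j)+2^j(x^{j-1}y+xy^{j-1}).$$
We also have
$$\tfrac12x^s-y^s\le|v_a-v_b|^\gamma\le2(x^s+y^s)$$
and
$$(x^s+y^s)(x^{j-1}y+xy^{j-1})\le2(x^{j-1+s}y+xy^{j-1+s}).$$
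Averaging over pairs gives
$$\mathcal L\nu_j\le\frac N{N-1}\Big[-\frac13\nu_{j+s}+c\,(\nu_j+\nu_{j-1+s})\Big]\le c'-\frac16\nu_{j+s},$$
with constants that depend only on $(\gamma,j)$. By Jensen's inequality, $\phi(t)=\sigma(F_t\nu_j)$ satisfies the Riccati type inequality
$$\phi'\le c'-\tfrac16\,\phi^{1+s/j}.$$
Hence $\phi(t)\le\max\{\phi(0),c''\}$ and $\phi(t)\le c''(1+t^{-j/s})$, for some $c''$ that depends only on $(\gamma,j)$. ∎

### 9.2 Decay of the entropy

Suppose first that $F_0$ is bounded above and away from zero. The maximum principle gives $\Lambda(F_t)\le\Lambda(F_0)$. By (3), (10) and Lemma 9.1, for every fixed $R\ge1$ and all $t\ge1$,
$$\partial_t\mathrm{Ent}(F_t)\le-\frac1{cR^3}\Big(\mathrm{Ent}(F_t)-cR^{3-k}\Lambda(F_0)\Big),$$
with $c=c(\gamma,k)$. Since $\mathrm{Ent}(F_1)\le\Lambda(F_0)$, we obtain
$$\mathrm{Ent}(F_t)\le\Lambda(F_0)\Big[\exp\Big(-\frac{t-1}{cR^3}\Big)+cR^{3-k}\Big].$$
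We now choose $R=t^{1/6}$ and $k\ge6j+3$. This gives, for all $t\ge0$,
$$\mathrm{Ent}(F_t)\le c(\gamma,j)\,(1+t)^{-j}\,\Lambda(F_0).\tag{15}$$
By lower semicontinuity of the entropy, (15) extends to every bounded $F_0$.

Now let $F_0$ be any density with finite entropy. Set
$$A_1=\{\log F_0<1\},\qquad A_l=\{l-1\le\log F_0<l\}\quad(l\ge2),\qquad w_l=\sigma(F_01_{A_l}).$$
When $w_l>0$, the density $F_0^l=F_01_{A_l}/w_l$ satisfies $\Lambda(F_0^l)\le N+l+\log(1/w_l)$. Since $\sum_l\exp(-l)\le1$, Gibbs' inequality gives
$$\sum_lw_l\log(1/w_l)\le\sum_lw_l\,l\le1+\sigma(F_0\log_+F_0)\le2+\mathrm{Ent}(F_0).$$
The master equation is linear and the entropy is convex. Applying (15) to each $F_0^l$, we conclude that
$$\mathrm{Ent}(F_t)\le\sum_lw_l\,\mathrm{Ent}(F_t^l)\le c(\gamma,j)\,(1+t)^{-j}\,\big(N+4+2\,\mathrm{Ent}(F_0)\big).\qquad∎$$

## 10 Conclusion

We have proved entropy production inequalities and an entropic relaxation rate for Kac's three dimensional particle system, with constants that do not depend on the number of particles. The mechanism is that the sample moments of every sub-ensemble satisfy the same Foster–Lyapunov inequality under the heat flow. Fast particles can then be treated in large sub-ensembles, at a cost that is controlled by moments alone.

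Three questions remain open.

The first is whether hard spheres satisfy $\mathrm{Ent}(F_t)\le c\exp(-\lambda t)\,\mathrm{Ent}(F_0)$ uniformly in $N$. Exponential relaxation is known for the Boltzmann equation in total variation [16]. By the semigroup property, it would suffice to remove the additive constant $1$ from the bracket in Theorem 3.3.

The second concerns rates with $\gamma\le0$ under moment assumptions on the initial law. The weights $x_T^s$ in (12) are then no longer dominated by the collision rate.

The third is to find explicit constants. Our only compactness argument is the three-particle estimate proved below.

## Appendix

### Proof of Lemma 6.1

By working on each $T$-fibre, we may assume that $N=3$, $w=1$ and $\sigma(F)=1$.

We label a pair $e$ by the index $a$ of the third particle. We write $E_a=E_e$ and $U_a=\{\theta_e>1/4\}$. The three numbers $\theta_e$ sum to $3$, and their square roots satisfy the triangle inequality. Hence every point lies in at least two of the sets $U_a$.

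Since $U_a$ is a union of fibres, the operator
$$\widehat E_af=1_{U_a}E_af+1_{U_a^c}f$$
is a conditional expectation. It satisfies $\Phi(F,\widehat E_aF)=1_{U_a}\Phi(F,E_aF)$. We set
$$V=\widehat E_1\widehat E_2\widehat E_3\widehat E_1,\qquad K=VV^*.$$
By Lemma 1.1, it suffices to show that some power of $K$ has a kernel within $1/4$ of $1$.

**Five alternating collisions give a bounded density.** For $a\ne b$, the velocities $y=v_a$ and $y'=v_b$ satisfy
$$\varphi(y,y'):=|y|^2+|y'|^2+y\cdot y'-1=0.$$
After the collision $E_a$, the vector $y'$ is uniform on the sphere with centre $-y/2$ and radius $r(y)=(1-3|y|^2/4)^{1/2}$. On $U_a$ we have $r(y)>r_0:=8^{-1/2}$. Let $Q$ be this transition kernel, restricted to $\{r(y)>r_0\}$. Then, as a weak limit,
$$Q(y,dy')=\lim_{\eta\to0}\ \frac{1_{\{r(y)>r_0\}}}{2\pi r(y)}\ \frac{1_{\{|\varphi(y,y')|<\eta\}}}{2\eta}\,dy'.$$
When $\varphi(y,y')=0$, the quantity
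$$\varphi(y',y'')=|y''|^2-|y|^2+y'\cdot(y''-y)$$
is affine in $y'$. By Archimedes' theorem, it is uniformly distributed on an interval of length $2r(y)|y''-y|$. Therefore
$$Q^2(y,dy'')\le\frac{dy''}{4\pi r_0^2\,|y''-y|}.$$
The velocities are bounded, and $|y|^{-1}$ is locally square integrable in $\mathbb R^3$. So $Q^4$ has a bounded Lebesgue density.

Under $\sigma$, the density of $v_a$ is proportional to $r(v_a)$, and is thus bounded below on $U_a$. It follows that a product of five kernels $1_{U_a}E_a$, with consecutive labels distinct, has a bounded density with respect to $\sigma$. Further factors of this form preserve the bound.

**The kernel of $K^5$ is bounded.** Run the Markov chain described by the word $K^5$. Call a step $\widehat E_a$ *effective* if the current state lies in $U_a$. Of two adjacent steps with different labels, at least one is effective. Any two labels are adjacent somewhere in $V$. Hence each copy of $V$ contains an effective step whose label differs from the last effective label before that copy.

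After merging repetitions, the sequence of effective labels thus has length at least five. There are finitely many patterns of effective steps. The contribution of each one is dominated by a product of the kind just considered. This proves the claim.

**The fixed points of $K$ are constant.** Let $Kf=f$ in $\mathbb L_2(\sigma)$. The $\widehat E_a$ are orthogonal projections, so $\widehat E_af=f$ for every $a$. Thus $f$ is invariant on $U_a$ under the rotations of the corresponding relative velocity.

Let $O$ be the set of points of $U_1\cap U_2\cap U_3$ at which $v_1,v_2,v_3$ are not collinear. On $O$, the generators of these rotations span the tangent space. Indeed, a tangent vector $p$ orthogonal to all of them satisfies $p_a-p_b=\beta_{ab}(v_a-v_b)$ for some scalars $\beta_{ab}$. Summing around the triangle shows that these scalars are equal. So $p$ is a multiple of $v$, and hence $p=0$. The distributional gradient of $f$ therefore vanishes on $O$.

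The set $O$ is connected. Its triples of squared side lengths form a convex set, because the Gram matrix depends linearly on them, and centred triangles with given sides form a single $SO(3)$-orbit. So $f$ is constant on $O$.

Almost every fibre in $U_a$ contains a nondegenerate isosceles triangle whose two other pairs have $\theta\ge1/2$. Such a fibre meets $O$ in a nonempty relatively open set. Hence $f$ takes the same constant value on each $U_a$, and so on $\mathbb S_3$.

**End of the proof.** The operator $K$ is a nonnegative self-adjoint contraction, $K^5$ is Hilbert–Schmidt, and the eigenvalue $1$ is simple. So $K$ has norm $\rho<1$ on the functions of zero mean. Since $K^5$ has a bounded kernel,
$$\|K^{10+j}-\sigma\|_{\mathbb L_1\to\mathbb L_\infty}\le\|K^5\|_{\mathbb L_2\to\mathbb L_\infty}\ \rho^{\,j}\ \|K^5\|_{\mathbb L_1\to\mathbb L_2}\ \xrightarrow[j\to\infty]{}\ 0.\qquad∎$$
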